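# Single-exponential approximation schemes for load balancing, and a $2^{O(1/\varepsilon)}$ scheme for identical machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kones and Levin gave an EPTAS for load balancing with $\tau$ machine types, speeds, activation costs and job rejection. Its running time is doubly exponential in $1/\varepsilon$. We reduce this to a single exponential whose exponent is nearly linear in $\tau/\varepsilon$. For makespan minimization on identical machines we give a deterministic scheme with running time $2^{O(1/\varepsilon)}+|I|^{O(1)}$. The best previous exponential term for that problem was $2^{O((1/\varepsilon)\log(1/\varepsilon))}$.

## 1. Introduction

**Problem P** [13]. There are $m$ machines, $n$ jobs and $\tau$ types. Machine $i$ has speed $s_i>0$. It must be given a type $t_i$ at cost $\alpha_i(t_i)\ge0$, subject to $\sum_i\alpha_i(t_i)\le\hat A$. Job $j$ has size $p_j(t)\in(0,\infty]$ on type $t$. It is either assigned to a machine or rejected at penalty $\pi_j\in(0,\infty]$. The load $\Lambda_i$ is the total size on machine $i$ divided by $s_i$. We minimize
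$$F(\Lambda)+\sum_{j\text{ rejected}}\pi_j,\qquad F(\Lambda)=\psi\max_i\Lambda_i+(1-\psi)\sum_i\Lambda_i^\phi ,$$
where $0\le\psi\le1$ and $\phi>1$ is a constant. The *makespan* case has $\psi=1$ and no rejection.

All finite data are rational, $|I|$ is the input length, and $0<\varepsilon\le1/4$. Logarithms are binary. Hidden constants may depend on $\phi$ but not on $\tau$. Let $\rho=s_{\max}/s_{\min}$, and let $\nu\le\min\{m,1+\log\rho\}$ be the least number of intervals $[x,2x)$ that cover all speeds.

### Previous results

Write $k=1/\varepsilon$.

- **Problem P.** Kones and Levin [13] obtain time $f(\varepsilon,\tau)\,m^{O(\tau)}|I|^{O(1)}$. They solve a mixed integer linear program (MILP) with exponentially many integer variables, so their $f$ is doubly exponential. We know of no later improvement for P.
- **Makespan with pre-specified types and speeds.** Berndt, Brinkop, Jansen, Mnich and Stamm [2], improving on Jansen and Maack [10], obtain $2^{O(\tau\log\tau\cdot k\log^3k\log\log k)}+O(\tau n)$.
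- **Makespan on identical or related machines** ($\tau=1$). Jansen [9] recently obtained $2^{O(k\log k)}+O(n)$, the best bound for both problems. He notes that the known lower bound [5] does not exclude $2^{O(k)}$.

### New results

**Theorem 1.** *Let $d=\tau\varepsilon^{-1}\log(1/\varepsilon)$. A $(1+\varepsilon)$-approximate solution of P can be computed with high probability in time*
$$2^{O(d\log\log d)}\,\nu^{\tau}\,|I|^{O(1)},$$
*and deterministically in time $2^{O(d\log d)}\nu^\tau|I|^{O(1)}$. If the types are pre-specified, the factor $\nu^\tau$ can be omitted.*

Even the deterministic bound has a smaller exponent than that of [2], and it also allows rejection and the general objective.

**Theorem 2.** *Makespan minimization on related machines has a deterministic $(1+\varepsilon)$-approximation with running time $2^{O(\varepsilon^{-1}\log(2\rho))}+|I|^{O(1)}$. For identical machines, or any bounded speed ratio, this is*
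$$2^{O(1/\varepsilon)}+|I|^{O(1)}.$$

This improves the exponent of [9] whenever $\rho=(1/\varepsilon)^{o(1)}$.

The third result explains the shape of Theorem 1. As in [9], we use the *weak* Exponential Time Hypothesis: for no $\gamma>0$ can 3-SAT with $S$ variables and clauses be solved in time $2^{O(S^{1-\gamma})}$.

**Theorem 3.** *The following hold already in the makespan case of P.*

*(a) Approximation within any constant factor is W[1]-hard with parameter $\tau$.*

*(b) Under the weak ETH, for no $\gamma>0$ is there a scheme with running time $2^{O((\tau+1/\varepsilon)^{2-\gamma})}|I|^{O(\tau)}$, even when $\nu=1$.*

Thus $\nu^\tau$ cannot be dropped in general unless FPT = W[1]. Under the weak ETH, the product $\tau/\varepsilon$ cannot be replaced by a sum.

**Scope.** Our improvements concern the exponential term. Our dependence on the input is polynomial, while in [2, 9] it is linear. Two special cases keep better bounds from earlier work. For makespan on related machines with unrestricted $\rho$, the exponent in [9] is smaller than that of Theorem 1 by a factor $\log\log k$. For $\sum_i\Lambda_i^\phi$ on identical machines, [6] achieves the exponent $\tilde O(\sqrt k)$.

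**Methods.** Theorem 1 keeps the outline of [10, 13]: guess, solve a MILP, and round. We build a MILP for all of P whose integer variables occur in only $O(d)$ rows, with columns of $\ell_1$-norm at most 3. The main new idea behind Theorem 2 is to replace the constraints for individual job sizes by convex inequalities that tolerate a relative error. A dynamic program can then describe a partial solution on identical machines by $O(1/\varepsilon)$ bits, although there are $\Theta(\varepsilon^{-1}\log(1/\varepsilon))$ rounded sizes.

Throughout, $E\ge64$ is a power of two and $\delta=1/E$. We prove ratios $1+O(\delta)$, so $E=\Theta(1/\varepsilon)$ suffices.

## 2. Slots and splits

The grid and the parity argument below are due to Berndt, Deppert, Jansen and Rohwedder [3]. Lemma 4 is a variant of Jansen's merge-tree lemma [9, Lemma 3.3] in which all operations are exact.

Let $G=\{a2^h: a,h\in\mathbb Z,\ 1\le a\le2E,\ h\ge0\}$. In the *level* $[2^k,2^{k+1})$, the grid $G$ consists of the multiples of the *spacing* $\max\{1,2^k/E\}$. Rounding a positive integer, or a real number at least $E$, up or down to $G$ changes it by a factor of at most $1+\delta$. Every interval $[x,2x)$ or $(x,2x]$ contains at most $E$ grid points.

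A *split* of $w\in G$ replaces a slot of size $w$ by two *parts* of sizes $a\ge b$ in $G$ with $a+b=w$. Since $a\in[w/2,w)$, each $w$ has at most $E$ splits. Also $b\ge w/(2E)$, because $b$ is at least the gap between $w$ and its predecessor in $G$. We say that $w$ *yields* a multiset if that multiset can be obtained from one slot of size $w$ by splitting and discarding slots.

**Lemma 4.** *Each grid point yields every smaller one. Every nonempty multiset of grid points with sum $P$ is yielded by some $w\in G$ with $w\le(1+12\delta)P$.*

*Proof.* Consecutive grid points differ by a power of two, which lies in $G$. This gives the first claim.

Next let $a\ge b$ be in $G$, and let $w$ be $a+b$ rounded up to $G$. Then $w\le2a$, so $w-a$ lies in $[b,a]$. It is a multiple of the spacing at $a$, and hence lies in $G$. Thus $w$ yields $\{a,b\}$.

Among three elements of one level, two have the same parity in units of the spacing, and their sum lies in $G$. Replace such pairs by their sums until each level has at most two elements. Call the remaining elements $x_1\le\dots\le x_q$. Their prefix sums satisfy $P_i\le6x_i$.

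Put $w_1=x_1$, and let $w_i$ be $w_{i-1}+x_i$ rounded up to $G$. Then $w_q$ yields the multiset. If $w_{i-1}\le(1+12\delta)P_{i-1}$, then $w_{i-1}+x_i\le2P_i\le12x_i$, and so
$$w_i\le w_{i-1}+x_i+12\delta x_i\le(1+12\delta)P_i.$$
The lemma follows by induction. ∎

Given multiplicities for the splits, let $\mathrm{out}(w)$ be the number of splits of $w$, and let $\mathrm{in}(w)$ be the number of parts of size $w$.

**Lemma 5.** *Suppose there are $n_w$ items and $u_w$ root slots of each size $w\in G$. Suppose nonnegative integer split multiplicities satisfy*
$$n_w+\mathrm{out}(w)\le u_w+\mathrm{in}(w)\quad\text{for all }w.$$
*Then, in polynomial time, the items can be distributed among the roots so that no root receives more than its size.*

*Proof.* Process the sizes in increasing order. When we reach $w$, both parts of every split of $w$ have been filled, possibly with nothing. Together they hold a bundle of total size at most $w$. Put these bundles and the items of size $w$ into distinct roots or parts of size $w$. The inequality says that there are enough of these. Only nonempty bundles need to be stored. ∎

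## 3. Proof of Theorem 1

### 3.1 MILPs with sparse integer columns

A bounded rational MILP with $k$ integer variables and encoding length $L$ can be solved deterministically in time $k^{O(k)}L^{O(1)}$ [12, 14].

It can also be solved with high probability in time $(\log 2k)^{O(k)}L^{O(1)}$. Indeed, Reis and Rothvoss [15] prove this bound for finding an integer point in a convex body given by a separation oracle. Use binary search on the objective, and project the feasible region onto the integer coordinates. Thicken the projection by $2^{-\mathrm{poly}(L)}$, which makes it full-dimensional and adds no integer point. Linear programming supplies the oracle.

The next lemma combines the counting argument of Eisenbrand and Shmonin [8] with the support enumeration of Rohwedder and Węgrzycki [16]. See [7] for related work.

**Lemma 6.** *Let $A\in\mathbb Z^{r\times k}$ have columns of $\ell_1$-norm at most 3, and let $g\in\mathbb Q^k_{\ge0}$. In time $2^{O(r)}$ times a polynomial, one can list $2^{O(r)}$ sets of at most $10r$ columns with the following property. For every $x\in\mathbb Z^k_{\ge0}$ there is $x'\in\mathbb Z^k_{\ge0}$ whose support is listed, with $Ax'=Ax$ and $g^Tx'\le g^Tx$.*

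*Proof.* Order $\mathbb Z_{\ge0}^k$ lexicographically by $(g^Tx,x_1,\dots,x_k)$. This is a translation-invariant well-order. Call $x$ *canonical* if it is the least vector with image $Ax$. If $x$ is canonical and $0\le y\le x$, then $y$ is canonical, since otherwise we could replace $y$ inside $x$ by a smaller vector with the same image.

Taking $z=2^{-1/6}$, the number of $v\in\mathbb Z^r$ with $\|v\|_1\le3s$ is at most
$$z^{-3s}\sum_{v\in\mathbb Z^r} z^{\|v\|_1}=z^{-3s}\Big(\frac{1+z}{1-z}\Big)^r\le2^{s/2+5r}.$$

Let a canonical vector have support $S$ of size $s$. The indicator vectors of the $2^s$ subsets of $S$ are canonical, so they have distinct images. Hence $2^s\le2^{s/2+5r}$ and $s\le10r$. Moreover, $A\mathbf 1_S$ is one of at most $2^{10r}$ vectors of norm at most $30r$.

For each such vector $v$ and each $s\le10r$, list the least set $S$ with $|S|=s$ and $A\mathbf 1_S=v$, if there is one. By translation invariance, dynamic programming over the columns finds these sets. The list contains the support of every canonical vector. ∎

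Consider a bounded MILP whose integer variables are nonnegative, have nonnegative costs, and occur in only $r$ constraints, with integer columns of norm at most 3. Trying every listed support solves it in randomized time $2^{O(r\log\log r)}L^{O(1)}$, or in deterministic time $2^{O(r\log r)}L^{O(1)}$.

### 3.2 Rounding and guessing

Multiply all sizes and speeds by a common denominator. Round sizes up and speeds down to $G$. No solution becomes cheaper, and none becomes more expensive by a factor above $(1+\delta)^{2\phi}$. We work with the rounded instance.

The option of rejecting all jobs is checked directly. Otherwise, fix an optimal solution. Give each nonempty machine $i$ a root slot $w_i$ by Lemma 4, and put $\lambda_i=w_i/s_i$. For empty machines put $\lambda_i=0$. Let $C^*$ be $F(\lambda)$ plus the penalties of this solution. Then $C^*\le(1+12\delta)^\phi\,\mathrm{OPT}$.

We guess:

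- the value $T=\max_i\lambda_i$;
- the set of types that occur, and the largest speed $S_t$ in each such type $t$;
- for each such $t$, the least number $T_t\in\{2^{-h}T:h=0,\dots,\lceil\log\tau\rceil\}$ that is at least $\lambda_i$ for all machines $i$ of type $t$.

The value $T$ is a grid point of polynomial bit length divided by a speed, so it has $(E|I|)^{O(1)}$ candidates. The second guess has at most $(2E\nu)^\tau$ outcomes, and is unnecessary for pre-specified types. The third has at most $(2+\log\tau)^\tau$ outcomes.

Each $T_t$ is at most $T/\tau$, or at most twice the largest $\lambda_i$ of its type. Therefore
$$\sum_tT_t^\phi\le(2^\phi+1)\sum_i\lambda_i^\phi. \tag{1}$$
From now on $t$ ranges over the guessed types. Put $W_t=S_tT_t$.

### 3.3 The MILP

All variables are nonnegative.

- $z_{it}$ assigns machine $i$ to type $t$.
- $y_{jt}$ assigns job $j$ to type $t$, and exists if $p_j(t)\le W_t$.
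- $y_{j0}$ rejects job $j$, and exists if $\pi_j<\infty$.
- $u_{tsw}$ counts machines of type $t$ and speed $s$ with root $w\in G$. It exists if $s\le S_t$ and $w\le sT_t$.
- $x_{t\sigma}$ is the multiplicity in type $t$ of a split $\sigma$ of a size $w\le W_t$. These variables define $\mathrm{in}_t$ and $\mathrm{out}_t$.

Minimize
$$\psi T+(1-\psi)\sum_{t,s,w}(w/s)^\phi u_{tsw}+\sum_j\pi_jy_{j0}$$
subject to the following constraints, for all values of the free indices:
$$\sum_tz_{it}=1,\qquad \sum_{i,t}\alpha_i(t)z_{it}\le\hat A,\qquad \sum_{i:s_i=S_t}z_{it}\ge1,\qquad y_{j0}+\sum_ty_{jt}=1, \tag{2}$$
$$\sum_wu_{tsw}\le\sum_{i:s_i=s}z_{it}, \tag{3}$$
$$\sum_{j:p_j(t)=w}y_{jt}+\mathrm{out}_t(w)\le\sum_su_{tsw}+\mathrm{in}_t(w). \tag{4}$$
Irrational cost coefficients are replaced by rationals within a factor $1+\delta$. This costs one more factor $1+\delta$, which we suppress.

Call $w$ *large for $t$* if $w>\delta^4W_t$. We require integrality only of $u_{tsw}$ with $w$ large, and of $x_{t\sigma}$ with $\sigma$ a split of a large size.

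For the correct guess, the optimal solution and its splits give a feasible point of value $C^*$. The feasible region is bounded. For the variables $x$, this follows from (4) by induction on decreasing $w$.

An integer variable occurs in (3) only if $s\ge w/T_t>\delta^4S_t$. It occurs in (4) only for sizes above $\delta^5W_t/2$, because a part of $w$ has size at least $w/(2E)$. So the integer variables occur in $O(\tau E\log E)=O(d)$ constraints, with columns of norm at most 3. Section 3.1 and the count of guesses give the claimed running times.

### 3.4 Constructing a schedule

Take an optimal MILP solution and set
$$\hat u=\lfloor u\rfloor,\qquad\hat x=\lceil x\rceil,\qquad\hat n_{tw}=\Big\lceil\sum_{j:p_j(t)=w}y_{jt}\Big\rceil .$$
We solve two transportation problems. Their bounds are integers, so they have integral optima.

1. Assign types to machines at minimum activation cost. Require at least $\sum_w\hat u_{tsw}$ machines of type $t$ and speed $s$, and at least one if $s=S_t$. Since $z$ is a fractional solution, the cost is at most $\hat A$.
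2. Assign jobs to types or reject them, at minimum penalty. Allow at most $\hat n_{tw}$ jobs of size $w$ in type $t$. Since $y$ is a fractional solution, the penalty is at most $\sum_j\pi_jy_{j0}$.

Place the roots counted by $\hat u$ on distinct machines of the right type and speed. Now consider (4) with $\hat n,\hat u,\hat x$.

If $w$ is large, the inequality still holds. All its terms other than the $y$-sum were integers and are unchanged.

Otherwise $w\in(2^{-k-1}W_t,2^{-k}W_t]$ for some integer $k\ge4\log E$. The left side has grown by at most $E+1$. The variables $u_{tsw}$ have speeds in $(2^{-k-1}S_t,S_t]$, so the right side has dropped by at most $(k+1)E$. Adding $(k+3)E$ extra roots of size $w$ restores the inequality. The extra roots of type $t$ have total size at most
$$E^2W_t\sum_{k\ge4\log E}(k+3)2^{-k}=\frac{8\log E+8}{E^2}\,W_t\le\delta W_t .$$
Put them all on one machine of type $t$ and speed $S_t$. This adds at most $\delta T_t$ to its load.

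Lemma 5 now schedules all accepted jobs. The makespan is at most $(1+\delta)T$. By convexity, $(a+\delta b)^\phi\le(1+\delta)^{\phi-1}(a^\phi+\delta b^\phi)$ for $a,b\ge0$. Hence
$$\sum_i\Lambda_i^\phi\le(1+\delta)^{\phi-1}\Big(\sum_{t,s,w}(w/s)^\phi u_{tsw}+\delta\sum_tT_t^\phi\Big).$$
By (1), for the correct guess the total cost is at most
$$(1+\delta)^\phi\big(1+(2^\phi+1)\delta\big)C^*=(1+O(\delta))\,\mathrm{OPT}.$$
We return the best schedule over all guesses. ∎

## 4. Proof of Theorem 2

### 4.1 Relaxing the constraints on job sizes

For $N\in\{2,4,8,\dots,E\}$, *band* $N$ is the interval $[1/N,2/N)$. It consists of $E/N$ *blocks* $[a\delta,(a+1)\delta)$ with $a\in\mathbb Z$. In each block we allow the $N$ sizes $a\delta+q\delta/N$, where $q\in\{0,\dots,N-1\}$ is the *offset*.

Let $V$ be the set of all these sizes. Rounding a number in $[\delta,1)$ down to $V$ loses a factor of at most $1+\delta$. For $c\in\mathbb Z_{\ge0}^V$, write $|c|=\sum_vvc_v$.

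Fix a vector $b\in\mathbb Z^V_{\ge0}$ that counts jobs. The following notation refers to one block of band $N$, with coordinates indexed by offset. For integers $x$, put
$$n(c)=\sum_qc_q,\qquad\Phi_c(x)=\sum_{q<x}(x-q)c_q,\qquad\beta(x)=\sum_{q<x}b_q .$$
The function $\Phi_c(x)$ is linear in $c$ and convex in $x$. Also $\beta(x)=\Phi_b(x)-\Phi_b(x-1)$, and
$$\beta(x)\le\Phi_b(x)\le N\beta(x)\qquad(0\le x\le N). \tag{5}$$

Define the *test points* of the block as follows. The first is $0$. The successor of a test point $x<N$ is the largest integer $x'\le N$ with
$$x'-x\le\sqrt N\qquad\text{and}\qquad\beta(x')\le(1+N^{-1/2})\,\beta(x+1). \tag{6}$$
The value $x+1$ satisfies (6), so the sequence increases and ends at $N$.

If $x<x'<x''$ are consecutive test points, maximality of $x'$ implies $x''-x>\sqrt N$ or $\beta(x'')>(1+N^{-1/2})\beta(x)$. Hence, for $X>0$ and $Y\ge2$,
$$\text{only }O(\sqrt N\log Y)\text{ test points satisfy }X<\beta(x)<XY. \tag{7}$$

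We say that $c$ **covers** $b$ if, in every block, $n(c)=n(b)$ and
$$\Phi_c(x)\le(1+1/N)\,\Phi_b(x)\quad\text{at every test point }x.$$

**Lemma 7.** *Let $c^1,\dots,c^m\in\mathbb Z^V_{\ge0}$, and suppose $c=\sum_ic^i$ covers $b$. Then the jobs can be assigned in polynomial time so that machine $i$ receives total size at most $(1+3\delta)|c^i|+\delta$.*

*Proof.* View $c^i$ as a multiset of *places* on machine $i$.

*Step 1: comparison within a block.* Let $x<x'$ be consecutive test points, and let $y\in(x,x']$ be an integer. By (6), the chord of $\Phi_b$ over $[x,x']$ has value at $y$ at most
$$\Phi_b(x)+(y-x)\beta(x')\le\Phi_b(x)+(y-x)\beta(x+1)+\beta(x+1)\le\Phi_b(y)+\beta(y).$$
Convexity of $\Phi_c$ and (5) give
$$\Phi_c(y)\le(1+1/N)\big(\Phi_b(y)+\beta(y)\big)\le\Phi_b(y)+3\beta(y)\le\Phi_b(y+3).$$
For $y\le0$ we have $\Phi_c(y)=0$. So $\Phi_c(y)\le\Phi_b(y+3)$ for all integers $y\le N$.

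Let the $k$-th smallest job of the block have offset $y$. The offsets of the $k$ smallest jobs sum to $ky-\Phi_b(y)$. The offsets of any $k$ places in the block sum to at least
$$k(y-3)-\Phi_c(y-3)\ge ky-\Phi_b(y)-3k.$$
One unit of offset is $\delta/N$, and every place has size at least $1/N$. This proves:

$(*)$ *The $k$ smallest jobs of a block have total size at most $1+3\delta$ times that of any $k$ places in the block.*

*Step 2: swaps.* We adapt the local search of Buchem, Rohwedder, Vredeveld and Wiese [4]. Start by giving each machine as many jobs from each block as it has places there. Put $L_i=(1+3\delta)|c^i|$. Call machine $i$ *light* if its total size is at most $L_i$, and *heavy* if it exceeds $L_i+\delta$. Draw an arc $i\to i'$ if $i$ holds a job $j$ and $i'$ holds a strictly smaller job $j'$ of the same block.

Suppose a heavy machine exists. The machines reachable from heavy machines hold a set of smallest jobs in every block. By $(*)$, their total size is at most the sum of their $L_i$, so one of them, $i'$, is light. Take the last arc $i\to i'$ of a shortest path from the heavy machines to $i'$, and swap its jobs $j$ and $j'$. Their sizes differ by less than $\delta$, so no machine becomes heavy. Repeat while a heavy machine exists.

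To bound the number of swaps, label each job by the distance of its machine from the heavy set. Within a block, the label of a job exceeds that of any strictly larger job by at most one. If we keep the old machine distances, the swap exchanges the labels $\ell$ of $j$ and $\ell+1$ of $j'$. The property survives, for two reasons:

- Every job larger than $j$ is larger than $j'$, so its label is at least $\ell$.
- Every job smaller than $j'$ is smaller than $j$, so its label is at most $\ell+1$.

Hence distances never decrease. They lie in $\{0,\dots,m-1,\infty\}$, so they change at most $m^2$ times. Rank the jobs by increasing size. While distances are unchanged, each swap increases the sum of rank times label over the jobs with finite labels. This sum is at most $n^2m$. ∎

### 4.2 A dynamic program with short keys

We use the Beck–Fiala theorem [1] in its form for real vectors: vectors of $\ell_1$-norm at most $t$ can be given signs so that their signed sum has $\ell_\infty$-norm at most $2t$.

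Recursive halving by discrepancy is due to Jansen and Rohwedder [11]. Jansen [9] also enforces only some constraints in each state, choosing them by job size. Here the choice is governed by the values $\Phi_b(x)$.

The number of vectors in $\mathbb Z^E_{\ge0}$ with sum at most $k$ is
$$\binom{E+k}{k}=\sum_j\binom Ej\binom kj\le\sum_j\frac{(Ek)^j}{j!^2}\le e^{2\sqrt{Ek}}. \tag{8}$$

**Lemma 8.** *Let $\mathcal O$ be a given set of operations $(a,C)\in\mathbb Z^r\times\mathbb Z^V_{\ge0}$ with $\|a\|_1\le3$ and $|C|\le1$. Suppose some list of $2^h$ operations, with repetitions allowed, has a given sum $(a^*,b)$. Then in time $2^{O(r+E)}(2^h|\mathcal O|)^{O(1)}$ one can find a list whose sum $(a^*,c)$ has $c$ covering $b$.*

*Proof.* In band $N$ put $H=32N^3$. For each *depth* $\ell\in\{0,\dots,h\}$ we make two definitions.

- A size with offset $q$ is *$\ell$-rare* if $\beta(q+1)\le2^\ell$.
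- A test point $x$ is *$\ell$-tracked* if $\mu_\ell(x):=2^{-\ell}\Phi_b(x)$ is less than $NH$.

Let $R_{N,\ell}(c)$ be the sum of $c_v$ over the $\ell$-rare sizes $v$ of band $N$. Each block has at most $2^\ell$ jobs of $\ell$-rare size, so $R_{N,\ell}(b)\le2^\ell E/N$.

A list of $2^{h-\ell}$ operations with sum $(a,c)$ is *admissible at depth $\ell$* if:

- **(A1)** $\|a-2^{-\ell}a^*\|_\infty\le32$, and $|n(c)-2^{-\ell}n(b)|\le H$ in every block;
- **(A2)** $R_{N,\ell}(c)\le E/N+80N$ in every band;
- **(A3)** $\Phi_c(x)\le\mu_\ell(x)+\max\{H,\mu_\ell(x)/N\}$ at every test point.

Its *key* consists of the vector $a$, all block counts $n(c)$, the entries $c_v$ for $\ell$-rare $v$, and the values $\Phi_c(x)$ for $\ell$-tracked $x$. The key is linear in $(a,c)$. Every coordinate of the key at depth $\ell$ is also a coordinate of the key at depth $\ell+1$.

**Step 1: admissible lists of one depth have only $2^{O(r+E)}$ keys.** By (A1), the vector $a$ has at most $65^r$ values, and each block count is described by $O(\log N)$ bits.

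Band $N$ has $E$ sizes. By (A2) and (8), its rare entries are described by $O(E/\sqrt N+\sqrt{EN})$ bits.

Now let $x$ be a tracked test point. If $\beta(x)\le2^\ell$, all offsets below $x$ are rare, so $\Phi_c(x)$ is already determined. Otherwise (5) gives $2^\ell<\beta(x)<2^\ell NH$. By (7), a block has $O(\sqrt N\log N)$ such points. By (A3), each of their values is an integer in $[0,(N+1)H]$, and is described by $O(\log N)$ bits.

Band $N$ has $E/N$ blocks. So the logarithm of the number of keys is
$$O(r)+\sum_{N=2,4,8,\dots,E}O\Big(\frac{E\log^2N}{\sqrt N}+\sqrt{EN}\Big)=O(r+E).$$

**Step 2: the assumed list has an admissible halving tree.** We halve the list recursively, obtaining a complete binary tree of depth $h$. To halve a list at depth $j$, associate with each operation $(a,C)$ a vector with three groups of coordinates:

- the entries of $a$;
- the numbers $C_v/N$, for every band $N$ and size $v$ in it;
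- the numbers $2^{-(\ell-j)/2}R_{N,\ell}(C)/N$, for every band $N$ and $j<\ell\le h$.

Sizes in band $N$ are at least $1/N$, and $|C|\le1$. So this vector has $\ell_1$-norm at most $3+1+\sum_{s\ge1}2^{-s/2}<8$.

Pair the operations arbitrarily, and apply Beck–Fiala to the differences within pairs. The signs decide which member of each pair goes to the left child. In every coordinate, the sum of each child then differs from half the sum of its parent by at most 16.

An error made when dividing depth $j$ is halved $\ell-j-1$ times before depth $\ell$. Thus a node at depth $\ell$ with sum $(a,c)$ satisfies
$$\|a-2^{-\ell}a^*\|_\infty\le32,\qquad|c_v-2^{-\ell}b_v|\le32N\quad(v\text{ in band }N).$$
These bounds imply (A1) and (A3). Condition (A2) follows from
$$R_{N,\ell}(c)\le2^{-\ell}R_{N,\ell}(b)+\sum_{j<\ell}2^{-(\ell-j-1)}\cdot16N\cdot2^{(\ell-j)/2}\le E/N+80N.$$

**Step 3: the algorithm.** For $\ell=h,\dots,0$, build a table. At depth $h$ the candidates are the single operations. At depth $\ell<h$ they are all concatenations of two entries, possibly equal, of the table at depth $\ell+1$. Keep one admissible candidate for each key that occurs. Step 1 gives the running time.

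We claim that, for every node of the tree in Step 2, the table at its depth contains a list with the same key. This is clear for leaves.

For a node at depth $\ell<h$, concatenate the table entries that match its two children. The result agrees with the node in every coordinate of the depth-$(\ell+1)$ key. It therefore has the right key at depth $\ell$. It also satisfies (A1) and (A2), and it satisfies (A3) at all $(\ell+1)$-tracked points. At any other test point, $\mu_{\ell+1}(x)/N\ge H$, so admissibility of the two entries gives
$$\Phi_c(x)\le2(1+1/N)\,\mu_{\ell+1}(x)=(1+1/N)\,\mu_\ell(x).$$
Hence the concatenation is admissible, which proves the claim.

The entry that matches the root has $a=a^*$, and $n(c)=n(b)$ in every block. At $0$-tracked points it has $\Phi_c=\Phi_b$. At the other test points, (A3) gives $\Phi_c\le(1+1/N)\Phi_b$. So $c$ covers $b$, and a scan of the last table finds a suitable list. ∎

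### 4.3 The scheme

We give a test for a target makespan $T$. It succeeds whenever $T\ge\mathrm{OPT}$, and on success it returns a schedule of makespan $(1+O(\delta))T$. The optimum lies between $p_{\max}/s_{\max}$ and $n$ times this value, so it suffices to try $O(E\log(2n))$ geometrically spaced targets.

Scale the sizes and the capacities $K_i=Ts_i$ so that $K_i\in[1,\rho]$. The test fails if some job exceeds $\rho$ or if the total size exceeds $\sum_iK_i$. Otherwise:

- set aside the *tiny* jobs, of size below $\delta$;
- round the *medium* jobs, with sizes in $[\delta,1)$, down to $V$, and let $b$ count them;
- round the *large* jobs, of size at least 1, up to $\delta G$.

We use Section 2 on the scaled grid $\Gamma=\delta G\cap(0,2\rho]$, which has $r=O(E\log(2\rho))$ points. Let $e_w$ be the unit vectors of $\mathbb Z^\Gamma$. Give machine $i$ the largest root $w_i\in\Gamma$ with $w_i\le(1+17\delta)K_i$, and put
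$$a^*=\sum_ie_{w_i}-\sum_{j\text{ large}}e_{p_j}.$$
The operations are:

- *splits* $(e_w-e_{w'}-e_{w''},0)$, where $w=w'+w''$;
- *fills* $(e_w,C)$, where $|C|\le\min\{w,1\}$ and $C=0$ is allowed;
- the null operation $(0,0)$.

A vector with $|C|\le1$ counts at most $N$ jobs in band $N$. By (8), there are at most $\prod_Ne^{2\sqrt{EN}}=2^{O(E)}$ such vectors, and we can list them in time $2^{O(E)}$. Run Lemma 8 with $h=\lceil\log(4\rho Em)\rceil$. The test succeeds if a list is found.

**If $T\ge\mathrm{OPT}$, the test succeeds.** Take a schedule of makespan at most $T$. On machine $i$, group the medium jobs into bundles of size at most 1, all but at most one of which exceed $1/2$. There are at most $2K_i+1\le3K_i$ bundles. Round each bundle size up to a multiple of $\delta$, which lies in $\Gamma$.

The bundles and large jobs now have total size at most $(1+4\delta)K_i$. Since $(1+12\delta)(1+4\delta)\le1+17\delta$, Lemma 4 shows that $w_i$ yields them. Record every split, a fill for every bundle, and an empty fill for every discarded slot. These operations sum to $(a^*,b)$. Each root ends in at most $2\rho E$ slots, so there are at most $4\rho Em$ operations. Pad the list with null operations.

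**A successful test gives a schedule.** Treat each large job as an item, and each fill $(e_w,C)$ as an item of size $w$. The equation $\sum a=a^*$ is the hypothesis of Lemma 5, with equality. That lemma distributes the items among the machines.

Let $c^i$ be the sum of the vectors $C$ placed on machine $i$, and assign the medium jobs by Lemma 7. In original sizes, machine $i$ receives at most
$$(1+\delta)\big((1+3\delta)w_i+\delta\big)=(1+O(\delta))K_i .$$
Finally, add each tiny job to a machine that is below its capacity. One exists by the check on the total size, and its total stays below $K_i+\delta\le(1+\delta)K_i$.

The running time is $2^{O(E\log(2\rho))}|I|^{O(1)}$. The inequality $xy\le x^2+y^2$ gives the additive form. ∎

## 5. Proof of Theorem 3

Both reductions have an *idle* type, which costs nothing and in which all sizes are infinite. Unspecified sizes are infinite, and unspecified activation costs exceed the budget. Sufficiently large finite sizes would work equally well.

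**(a)** We reduce from $k$-Clique on the vertex set $\{1,\dots,q\}$. Create types $a^+$ and $a^-$ for $a=1,\dots,k$. For each such type $t$ and each $h\in\{1,\dots,q\}$, create a machine of speed $M^h$ that can take type $t$ at cost $h$. The budget is $k(q+1)$. Let $h_t$ be the largest $h$ activated in type $t$, or $0$ if there is none.

A disjunction of conditions $h_t\ge g_t$, over distinct types and with $g_t\ge1$, is encoded by one job of size $M^{g_t}$ in each of these types. If all disjunctions hold, makespan at most $n$ is achievable. If one fails, the makespan is at least $M$. Choose $M$ larger than $n$ times the approximation factor. We encode:

1. $h_t\ge1$, for each non-idle type $t$.
2. $h_{a^+}\ge v+1$ or $h_{a^-}\ge q+1-v$, for each $a$ and each vertex $v$.
3. $h_{a^+}\ge u+1$ or $h_{a^-}\ge q+2-u$ or $h_{b^+}\ge v+1$ or $h_{b^-}\ge q+2-v$, for all $a<b$ and all equal or nonadjacent vertices $u,v$.

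The first two families force $h_{a^+}+h_{a^-}\ge q+1$, and the budget forces equality. The third family then says that $(h_{a^+},h_{b^+})\ne(u,v)$. So the vertices $h_{a^+}$ form a clique. Conversely, a clique $v_1,\dots,v_k$ satisfies all conditions within the budget, with $h_{a^+}=v_a$ and $h_{a^-}=q+1-v_a$. The number of types is $2k+1$.

**(b)** Take a formula with clauses of size at most three. With a linear increase in size, we may assume that each literal occurs at most twice: use one copy of a variable per occurrence, and link the copies by a cycle of implications. Let $S$ be the number of variables plus clauses.

Build a multigraph whose vertices are jobs and whose edges are coloured by machines. A variable $v$ gives a 4-cycle coloured $v_1,\bar v_1,v_2,\bar v_2$ in this order. A clause gives two vertices joined by one edge per literal, where the $k$-th occurrence of a literal $l$ has colour $l_k$. A perfect matching of a 4-cycle uses both colours of one literal, which we regard as false. Hence the formula is satisfiable exactly when there is a perfect matching with distinct colours.

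Let $D=\lceil\sqrt S\rceil$, $\varepsilon=1/(10D)$ and $\theta=1+3\varepsilon$. Then $\theta^D<1.35$ and $1+\varepsilon<\sqrt\theta$. Give each component a *position* $q\in\{0,\dots,D-1\}$, with at most $D$ components, and thus at most $4D$ edges, per position.

Next choose $\sigma_i\in\{0,\dots,D-1\}$ for each machine $i$ in turn. An edge of position $q$ and colour $i$ lies in the *cell* $(q,\sigma_i)$. A machine has at most two edges. By averaging, we can choose $\sigma_i$ so that their cells contain at most 8 edges so far. Thus no cell receives more than 10 edges.

Give the $k$-th edge of cell $(q,\sigma)$ the type $(\sigma-q,k)$. There are $O(D)$ types. Edges of one type have distinct positions and distinct colours.

Machine $i$ has speed $2\theta^{\sigma_i}$, so $\nu=1$. A job of position $q$ has *weight* $\omega(q)=2D^2-(D-q)^2$. On $[0,D-1]$ this function is increasing and strictly concave, with values in $[D^2,2D^2)$. For an edge of position $q$ and colour $i$, both endpoints have size $\theta^{\sigma_i}$ in the type of the edge, and machine $i$ can take this type at cost $2\omega(q)$. The budget is the total weight of the jobs.

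A perfect matching with distinct colours gives makespan 1 within the budget. Conversely, take a feasible schedule of makespan at most $1+\varepsilon$, and a machine activated for an edge of position $q$. A job of position $q'$ and finite size takes time $\theta^{q'-q}/2>1/2.7$ on it. So the machine holds at most two jobs.

A single job weighs less than $2\omega(q)$. Two jobs of positions $q',q''$ satisfy $\theta^{(q'+q'')/2-q}\le1+\varepsilon$ by the AM–GM inequality, so $q'+q''\le2q$. Their weight is then at most $2\omega(q)$, with equality only if $q'=q''=q$, that is, only for the endpoints of the edge.

So every machine costs at least the weight it holds. The budget forces equality on every machine, and the schedule is a perfect matching with distinct colours.

Since $\tau$ and $1/\varepsilon$ are $O(\sqrt S)$, a scheme as in (b) would decide the formula in time $2^{O(S^{1-\gamma/2}+\sqrt S\log S)}$. This contradicts the weak ETH. ∎

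## References

1. J. Beck, T. Fiala. "Integer-making" theorems. *Discrete Appl. Math.* 3 (1981).
2. S. Berndt, H. Brinkop, K. Jansen, M. Mnich, T. Stamm. New support size bounds for integer programming, applied to makespan minimization on uniformly related machines. arXiv:2305.08432.
3. S. Berndt, M. Deppert, K. Jansen, L. Rohwedder. Load balancing: the long road from theory to practice. ALENEX 2022.
4. M. Buchem, L. Rohwedder, T. Vredeveld, A. Wiese. Additive approximation schemes for load balancing problems. ICALP 2021.
5. L. Chen, K. Jansen, G. Zhang. On the optimality of approximation schemes for the classical scheduling problem. arXiv:1310.0398.
6. L. Chen, L. Tao, J. Verschae. Tight running times for minimum $\ell_q$-norm load balancing: beyond exponential dependencies on $1/\epsilon$. arXiv:2107.06261.
7. A. Dhar, T. Randolph, K. Węgrzycki. Integer programming with polyhedral constraints on the image. arXiv:2611.17311.
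8. F. Eisenbrand, G. Shmonin. Carathéodory bounds for integer cones. *Oper. Res. Lett.* 34 (2006).
9. K. Jansen. An EPTAS for makespan minimization on uniform machines. arXiv:2612.07761.
10. K. Jansen, M. Maack. An EPTAS for scheduling on unrelated machines of few different types. arXiv:1701.03263.
11. K. Jansen, L. Rohwedder. On integer programming, discrepancy, and convolution. *Math. Oper. Res.* 48 (2023).
12. R. Kannan. Minkowski's convex body theorem and integer programming. *Math. Oper. Res.* 12 (1987).
13. I. Kones, A. Levin. A unified framework for designing EPTAS for load balancing on parallel machines. *Algorithmica* 81 (2019); arXiv:1802.09828.
14. H. W. Lenstra, Jr. Integer programming with a fixed number of variables. *Math. Oper. Res.* 8 (1983).
15. V. Reis, T. Rothvoss. The subspace flatness conjecture and faster integer programming. arXiv:2303.14605.
16. L. Rohwedder, K. Węgrzycki. Space-efficient algorithm for integer programming with few constraints. arXiv:2409.03681.
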